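\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\newcommand{\pt}[2]{\par\bigskip\noindent\textbf{(#1) #2}\ }
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\textit{#1.}\ }{\hfill$\Box$\par}

\title{Moment maps and smoothings of Gorenstein threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an isolated Gorenstein threefold singularity, for instance the
cone over a $K3$ surface. We show that on the symplectic part of $T^1_X$ the
primary obstruction is a moment map, and that a smoothing component with
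Milnor fibre $F$ has dimension $\frac12(\dim T^1_X+\epsilon(X)-e(F))$, where
$\epsilon(X)$ is the Euler characteristic of the reflexive de Rham complex.
No assumption is made on the singularities of the deformation space. As an
application, a $\Q$-factorial Calabi--Yau (resp.\ Fano) threefold with
isolated canonical Gorenstein singularities can be smoothed (resp.\ smoothed
with a given anticanonical $K3$ surface kept fixed), provided each singular
point has a smoothing component with vanishing cycles.
\end{abstract}

To extend a projective variety is to deform its affine cone in negative
weight. For a $K3$ surface this cone is an isolated Gorenstein threefold
singularity, and the following result says that its deformations of negative
weight are usually unobstructed.

\pt{0.1}{Theorem} (Ciliberto--Dedieu--Sernesi \cite{CDS}).
{\it Let $S\subset\PP^g$ be a $K3$ surface of genus $g\geq 11$ and Clifford
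index greater than $2$. Each class in $\HH^1(T_S(-1))$ is the ribbon of $S$
in some threefold $V\subset\PP^{g+1}$ having $S$ as a hyperplane section.}

\bigskip
For a non-zero class, $V$ is a Fano threefold with isolated canonical
Gorenstein singularities. Two problems remain. The first is to understand
the deformations of a Gorenstein threefold singularity when they \emph{are}
obstructed, as happens already for toric singularities \cite{Al}. The second
is to decide whether $V$ can be made smooth without moving $S$. Deformations
of $V$ fixing $S$ are governed by $\Omega^2$, like those of a Calabi--Yau
threefold. So the second problem is of the same nature as the smoothing
problem studied by Friedman \cite{Fr}, Namikawa--Steenbrink \cite{NS} and
Gross \cite{Gr}; see also Friedman--Laza \cite{FL}. The closest general
result is the following.

\pt{0.2}{Theorem} (Namikawa \cite{Na}).
{\it A $\Q$-factorial Calabi--Yau threefold with isolated canonical
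singularities is smoothable if each of its singularities is smoothable and
has a smooth semi-universal deformation space.}

\bigskip
The aim of this article is to treat singular, and possibly reducible,
deformation spaces. The guiding fact is that in dimension three the
obstructions are dual to the volume preserving vector fields, and smoothing
components behave like coisotropic subvarieties (Theorem~(2.2)). The
underlying duality gives their exact dimension (Theorem~(2.3)).

With this formula, the smoothness assumption of Theorem~(0.2) can be
replaced by a dimension count. The outcome is Theorem~(2.7), which holds for
arbitrary smoothing components and without $\Q$-factoriality, for
Calabi--Yau threefolds and for threefolds containing a fixed $K3$ surface
alike. Theorem~(0.2) is a special case of its Corollary~(2.9).

Two things are not proved here. The moment map description is obtained only
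for the quadratic part of the obstruction. And in the $\Q$-factorial case
our method removes every singular point except those whose smoothing has
$b_3(F)=0$. We know no such singular point in dimension three, but we have
not been able to exclude them. This is the reason for the hypothesis on
vanishing cycles in Corollary~(2.9).

The results are stated in \S\,2. The local proofs occupy \S\,3--4, and the
global ones \S\,5--7.

\section{Notation and conventions}

The ground field is $\C$. Singular cohomology has complex coefficients, and
$e$ is the topological Euler characteristic. For a normal variety,
$\Omega^{[p]}$ is the reflexive hull of $\Omega^p$ and $\Theta$ is the
tangent sheaf.

A \emph{singularity} is a germ $(X,x)$ of Gorenstein analytic threefold with
an isolated singular point at $x$. We also write $X$ for a contractible
Stein representative. We denote by:
\begin{itemize}
\item $U=X\setminus\{x\}$, $L$ the link, and $\Omega$ a generator of
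$\omega_X$, which identifies $\Theta_U$ with $\Omega^2_U$;
\item $\Def(X)$ the base of the semi-universal deformation, $T^1$ its
tangent space, and $\tau=\dim T^1$; since $X$ has depth $3$, one has
$T^1=\HH^1(U,\Theta_U)$ \cite{Sch};
\item $\epsilon(X)=\sum_p(-1)^p\dim\HH^p(\Omega^{[\bullet]}_{X,x},d)$; these
dimensions are finite for smoothable $X$ by (4.3).
\end{itemize}

A \emph{smoothing component} is an irreducible component $Z$ of $\Def(X)$
with smooth general fibre. This fibre is the \emph{Milnor fibre} $F$. It is
connected, has boundary $L$, and $b_1(F)=0$ \cite{GS}. We often use that a
Stein space of dimension $3$ has no homology in degree greater than $3$
\cite{Nar}. In particular $\HH^2(F,L)\cong\HH_4(F)=0$, so $b_1(L)=0$ and
$b_2(F)\leq b_2(L)$. We set
\[
\nu(F)=\tfrac12\bigl(b_3(F)+b_2(L)-b_2(F)\bigr).
\]
The radical of the intersection form on $\HH_3(F)$ has dimension
$b_2(L)-b_2(F)$. Hence $\nu(F)$ is the dimension of a maximal isotropic
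subspace. It is an integer, and it is positive if and only if $b_3(F)>0$.

A \emph{pair} $(Y,S)$ consists of a projective threefold $Y$ with isolated
canonical Gorenstein singularities and $h^1(\OO_Y)=h^2(\OO_Y)=0$, and of
$S\in|-K_Y|$ which is either empty or a smooth $K3$ surface. In the first
case $Y$ is a \emph{Calabi--Yau threefold}. In both cases $S$ lies in the
smooth locus $Y^\circ$. We denote by $\rho(Y)$ the Picard number and by
$\sigma(Y)=b_2(Y^\circ)-\rho(Y)$ the \emph{defect}; it vanishes if $Y$ is
$\Q$-factorial, see (6.1). A \emph{deformation of $Y$ fixing $S$} over a
base $B$ is a deformation of $Y$ together with an embedding of $S\times B$
over $B$ extending the given one.

\section{Main results}

\noindent\textbf{Singularities.}

\pt{2.1}{}
Integration over $L$ defines a trace $\HH^2(U,\Omega^3_U)\to\C$. By local
duality, it makes $\HH^1(U,\Omega^1_U)$ the dual of
$T^1=\HH^1(U,\Omega^2_U)$. The exterior derivative is thus a map
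\[
d:(T^1)^\vee\longrightarrow T^1 ,
\]
whose image we call $\Sigma$. To $\eta\in\HH^0(U,\Omega^1_U)$ we associate
the vector field $\xi_\eta$ defined by $\xi_\eta\ctr\Omega=d\eta$. It
preserves $\Omega$, and acts on $T^1$ and on $\Sigma$ by Lie derivative.

For a one-parameter smoothing $\X\to\Delta$ of $X$, we let
$A_\X\subset T^1$ be the image of
$\HH^1(\X\setminus\{x\},\Theta_{\X/\Delta})$. It consists of the first order
deformations of $X$ which extend along the smoothing.

\pt{2.2}{Theorem.}
{\it Let $X$ be a singularity.
\begin{enumerate}
\item[(i)] The formula $\varpi(d\alpha,d\alpha')=\int_L\alpha\wedge d\alpha'$
defines a symplectic form on $\Sigma$.
\item[(ii)] The primary obstruction $v\mapsto[v,v]\in\HH^2(U,\Theta_U)$ is a
moment map on $\Sigma$: with a universal sign,
\[
\int_L\eta\wedge\bigl([v,v]\ctr\Omega\bigr)=\pm\,\varpi(\xi_\eta\cdot v,\,v)
\qquad\text{for all }v\in\Sigma,\ \eta\in\HH^0(U,\Omega^1_U).
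\]
\item[(iii)] If a smoothing $\X$ lies on the component $Z$, then
$\dim A_\X=\dim Z$, and $A_\X$ is coisotropic, i.e.\
$d(A_\X^\perp)\subset A_\X$.
\end{enumerate}}

The proof is given in (3.1) and (4.4). The map $d$ was already used in
\cite{NS}. For hypersurfaces, a Poisson structure on the base of the
deformation was constructed from the intersection form by Givental and
Varchenko \cite{GV}. The form $\varpi$ is a holomorphic version of the
helicity pairing of divergence-free vector fields.

\pt{2.3}{Theorem.}
{\it Let $Z$ be a smoothing component of a singularity $X$, with Milnor
fibre $F$. Then
\[
2\dim Z=\tau+\epsilon(X)-e(F).
\]}

That $2\dim Z+e(F)$ is independent of $Z$ can be extracted from the
Riemann--Roch method of Wahl \cite{Wa} and Looijenga \cite{Lo}. What we need
is the value of this constant in terms of $\tau$, which gives the
codimension of $Z$ in $T^1$.

\begin{proof}[Proof of Theorem (2.3)]
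Choose a smoothing on $Z$, and let $c_p$ be the number of conditions for a
reflexive $p$-form on $X$ to extend to it, see (4.1). Then
\begin{align*}
\epsilon(X)-e(F)&=c_0-c_1+c_2-c_3 &&\text{by Lemma (4.3)}\\
&=-(\tau-\dim Z)+\dim Z &&\text{by Lemma (4.2).}
\end{align*}
\end{proof}

\medskip
Since $\dim Z\leq\tau$, with equality exactly when $\Def(X)$ is smooth, one
Milnor fibre suffices to detect obstructions.

\pt{2.4}{Corollary.}
{\it Every Milnor fibre $F$ of $X$ satisfies $e(F)\geq\epsilon(X)-\tau$.
Equality holds if and only if $\Def(X)$ is smooth.}

\pt{2.5}{Examples.}
If $X$ is a cone, Cartan's formula for the Euler field shows that only the
$\C^*$-invariant forms contribute to $\epsilon(X)$. Over a Del Pezzo surface
these are the constants. Over a $K3$ surface there are in addition one
$2$-form and one $3$-form. In both cases $\epsilon(X)=1$.

\smallskip
(a) The cone over the Del Pezzo sextic has $\tau=3$. The complements of a
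hyperplane section in $(\PP^1)^3$ and in the flag threefold have $e=2$ and
$e=0$. We recover the dimensions $1$ and $2$ of the two components
\cite{Al}.

\smallskip
(b) Let $X$ be the cone over a polarized $K3$ surface $S$, and
$a=\sum_{k\geq1}h^1(T_S(-k))$. The weight $k$ part of $T^1$ is
$\HH^1(T_S(k))$ for $k\neq0$, and has dimension $19$ for $k=0$, so
$\tau=2a+19$ by Serre duality. A smooth Fano threefold $V$ with
anticanonical section $S$ gives a smoothing with $F=V\setminus S$. Its
component has dimension
\[
a+h^{2,1}(V)+21-\rho(V),
\]
whatever the genus and the Clifford index of $S$. Moreover every class of
non-zero weight lies in $\Sigma$, by Cartan's formula and the vanishing of
$\HH^1(U,\Omega^3_U)$. Thus Theorem~(2.2) computes the first obstruction to
integrating a ribbon over any polarized $K3$ surface.

\bigskip\noindent\textbf{Calabi--Yau and Fano threefolds.}

\pt{2.6}{}
Let $(Y,S)$ be a pair, and $D$ the base of the universal deformation of $Y$
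fixing $S$, see (5.1). Fix a classifying map $D\to\prod_x\Def(Y,x)$, where
$x$ runs over the singular points. Suppose a smoothing component $Z_x$ is
given for each $x$, with Milnor fibre $F_x$. Let $D_Z\subset D$ be the
preimage of $\prod_xZ_x$, and set
\[
e_Z=e(Y^\circ)+\sum_xe(F_x).
\]
Let $Y'$ be the fibre over a point of $D_Z$ with image $(z_x)$. Choose in
each $Z_x$ an arc through $z_x$ with smooth general fibre. This gives a
smoothing of every singular point $x'$ of $Y'$. We call its Milnor fibre
$F_{x'}$ an \emph{induced Milnor fibre}.

\pt{2.7}{Theorem.}
{\it Let $W$ be any irreducible component of $D_Z$. Then
\[
\dim W\geq\rho(Y)+\chi(\OO_Y)-\tfrac12e_Z .
\]
Moreover there are points of $W$ arbitrarily close to the origin whose fibre
$Y'$ satisfies, for every choice of the arcs,
\[
\sum_{x'\in\mathrm{Sing}(Y')}\nu(F_{x'})\leq\sigma(Y).
\]}

\begin{proof}
Take $Y'$ over a general smooth point of $W$, as in Proposition~(6.2). Let
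$ih^3(Y')$ be the dimension of its middle intersection cohomology, and put
$N=\sum\nu(F_{x'})$. Then
\begin{align*}
\tfrac12\,ih^3(Y')-1&\geq\dim W-\chi(\OO_Y)&&\text{by Proposition (6.2)}\\
&\geq\rho(Y)-\tfrac12e_Z&&\text{by Proposition (5.4)}\\
&=\rho(Y)-b_2(Y'^\circ)+\tfrac12\,ih^3(Y')-1+N&&\text{by Lemma (6.3)(i)}\\
&\geq-\sigma(Y)+\tfrac12\,ih^3(Y')-1+N&&\text{by Lemma (6.3)(ii).}
\end{align*}
The second line is the first assertion. Comparing the two ends gives the
second.
\end{proof}

\pt{2.8}{Definition.}
{\it A smoothing component $Z$ \emph{has vanishing cycles} if, for each
$z\in Z$ near the origin with singular fibre, there is an arc in $Z$ through
$z$, with smooth general fibre, for which some singular point of the fibre
over $z$ has a Milnor fibre with $b_3>0$.}

\bigskip
For a canonical singularity this holds if $\Def(X)$ is smooth. It also holds
if, on the normalization of $Z$, the general fibre over each component of
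the discriminant has a node; see Proposition~(7.2). The latter condition
only concerns general points of the discriminant, and allows $Z$ and
$\Def(X)$ to be singular.

\pt{2.9}{Corollary.}
{\it Let $(Y,S)$ be a pair with $Y$ $\Q$-factorial. Choose at each singular
point a smoothing component with vanishing cycles. Then $Y$ has a smoothing
which fixes $S$ and which lies, at each singular point, on the chosen
component.}

\begin{proof}
As $\sigma(Y)=0$, all induced Milnor fibres of the threefold $Y'$ of
Theorem~(2.7) have $b_3=0$. By Definition~(2.8), $Y'$ is smooth. So the
general fibre over $W$ is smooth, and a general arc in $W$ through the
origin is the required smoothing.
\end{proof}

\medskip
We now come back to the extensions of $K3$ surfaces.

\pt{2.10}{Corollary.}
{\it Let $S$ be a smooth anticanonical divisor in a Fano threefold $V$ with
isolated canonical Gorenstein singularities.
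\begin{enumerate}
\item[(i)] Assume that $V$ is $\Q$-factorial or that $\rho(S)=1$, and that
each singularity of $V$ has a smoothing component with vanishing cycles.
Then $S$ is an anticanonical divisor, with the same polarization, in a
smooth Fano threefold.
\item[(ii)] Assume that the singularities of $V$ are complete intersections.
Then $S$ is an anticanonical divisor, with the same polarization, in a Fano
threefold with at most $\rho(S)-\rho(V)$ singular points.
\end{enumerate}}

\begin{proof}
By Kawamata--Viehweg vanishing $(V,S)$ is a pair. Its small deformations are
Fano, and they induce the same polarization on $S$ because $\mathrm{Pic}(S)$
is discrete. By duality $\HH^2(V^\circ,S)\cong\HH_4(V\setminus S)=0$. So
$\HH^2(V^\circ)$, which is spanned by divisors by (6.1), embeds in
$\HH^2(S)$. Therefore $\sigma(V)\leq\rho(S)-\rho(V)$. In case (i) we get
$\sigma(V)=0$, which is all that the proof of Corollary~(2.9) uses. Case
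(ii) follows from Theorem~(2.7), as each singular point of the deformed
threefold has $\nu\geq1$ by Lemma~(7.1).
\end{proof}

\pt{2.11}{Question.}
{\it Can an isolated canonical Gorenstein threefold singular point have a
smoothing with $b_3(F)=0$?}

\medskip
If it cannot, Corollary~(2.9) says that a $\Q$-factorial Calabi--Yau
threefold with isolated canonical singularities is smoothable if and only if
its singularities are.

\section{The moment map}

\pt{3.1}{} \textit{Proof of Theorem (2.2), (i) and (ii).}
We use Dolbeault representatives on $U$. If $\theta$ is a
$\bar\partial$-closed $(2,2)$-form, then $\partial\theta$ is exact, so
\begin{equation}\tag{3.1.1}
\textstyle\int_L\partial\theta=0 .
\end{equation}
Apply this to $\theta=\alpha\wedge\alpha'$, where $\alpha,\alpha'$ are
$\bar\partial$-closed $(1,1)$-forms. We get
$\int_L\alpha\wedge\partial\alpha'=-\int_L\alpha'\wedge\partial\alpha$.
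So $d:(T^1)^\vee\to T^1$ is skew, and it induces a non-degenerate skew form
on its image. This is (i).

Represent $v\in\Sigma$ by a $(0,1)$-form with values in $\Theta_U$ such that
$v\ctr\Omega=\partial\alpha$. As $v\ctr\Omega$ is $\partial$-closed, the
Tian--Todorov identity \cite{Ti} gives
$[v,v]\ctr\Omega=\pm\partial(v\ctr v\ctr\Omega)$. Write $\xi=\xi_\eta$. By
(3.1.1) for $\theta=\eta\wedge(v\ctr v\ctr\Omega)$,
\[
\int_L\eta\wedge([v,v]\ctr\Omega)
=\pm\int_L(\xi\ctr\Omega)\wedge(v\ctr v\ctr\Omega)
=\pm\int_L(\xi\ctr v\ctr\Omega)\wedge(v\ctr\Omega).
\]
The second equality holds because both integrands are
$\pm\,\Omega(\xi,v,v)\,\Omega$. By Cartan's formula, the Lie derivative of
$v\ctr\Omega$ along $\xi$ is $\partial(\xi\ctr v\ctr\Omega)$, and
$\xi\ctr v\ctr\Omega$ is a $\bar\partial$-closed $(1,1)$-form. So the last
integral is $\varpi(\xi\cdot v,v)$. \hfill$\Box$

\section{Differential forms along a smoothing}

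\pt{4.1}{}
Let $t:\X\to\Delta$ be a good representative of a smoothing of $X$ lying on
$Z$. The local ring $(R,\m)$ of $\X$ at $x$ is Gorenstein of dimension $4$,
and $t$ is smooth away from $x$. Let $K^p$ be the reflexive hull of
$\Omega^p_{\X/\Delta}$; we use the same letter for its stalk at $x$. Then
$K^0\cong K^3\cong R$ and $K^2\cong(K^1)^\vee=\Theta_{\X/\Delta}$.

The module $K^p/tK^p$ has positive depth and agrees with $\Omega^p_U$ on
$U$. It is therefore a submodule of $\Omega^{[p]}_{X,x}$, with quotient
$\HH^1_\m(K^p/tK^p)$ of finite length $c_p$. We shall use Wahl's conjecture,
proved by Greuel and Looijenga \cite{GL}: \emph{the dimension of $Z$ equals
that of the cokernel of $\Theta_{\X/\Delta,x}\to\Theta_{X,x}$.}

\pt{4.2}{Lemma.}
{\it One has $c_0=c_3=0$, $c_2=\dim Z$, and $c_1+c_2=\tau$.}

\begin{proof}
The first equalities are clear, and the next one is the theorem just quoted.
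Set $M^p=\HH^2_\m(K^p)$. As $K^p$ is locally free on the punctured spectrum,
$M^p$ and $\HH^3_\m(K^p)$ have finite length. On such a module the kernel
and the cokernel of $t$ have the same dimension. The local cohomology
sequence of multiplication by $t$ gives
\[
c_p=\dim\ker(t\mid M^p)=\dim M^p/tM^p ,
\]
and an exact sequence
\begin{equation}\tag{4.2.1}
0\to M^p/tM^p\to\HH^1(U,\Omega^p_U)\to
\ker\bigl(t\mid\HH^3_\m(K^p)\bigr)\to0 .
\end{equation}
By duality on the punctured spectrum of $R$, the module $\HH^3_\m(K^2)$ is
Matlis dual to $\HH^2_\m((K^2)^\vee)=M^1$. So for $p=2$ the three terms of
(4.2.1) have dimensions $c_2$, $\tau$ and $c_1$.
\end{proof}

\pt{4.3}{Lemma.}
{\it The complex $\Omega^{[\bullet]}_{X,x}$ has finite dimensional
cohomology, and $\epsilon(X)=e(F)+\sum_p(-1)^pc_p$.}

\begin{proof}
The complex $K^\bullet$ has coherent terms and $t^{-1}\OO_\Delta$-linear
differential, and it resolves $t^{-1}\OO_\Delta$ away from $x$. For such a
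complex the hyperdirect images $\mathbf R^it_*K^\bullet$ are coherent; this
is Brieskorn's coherence theorem, in the form of \cite[Thm.~1]{vS}. Their
generic ranks are the numbers $b_i(F)$. Since $t$ is injective on each
$K^p$, the hypercohomology of $K^\bullet/tK^\bullet$ on $X$ is finite
dimensional, with Euler characteristic $e(F)$.

The zeroth cohomology sheaf of $K^\bullet/tK^\bullet$ is $\C_X$, the other
ones are supported at $x$, and $X$ is contractible. So this hypercohomology
is the cohomology of the stalk at $x$. That stalk is a subcomplex of
$\Omega^{[\bullet]}_{X,x}$, of codimension $c_p$ in degree $p$.
\end{proof}

\pt{4.4}{} \textit{Proof of Theorem (2.2)(iii).}
By (4.2.1), $A_\X$ is the subspace $M^2/tM^2$ of $T^1$, of dimension
$c_2=\dim Z$. Let $B=M^1/tM^1\subset(T^1)^\vee$. The product of a class in
$M^1$ with a class in $M^2$ lies in $\HH^3_\m(K^3)=0$. Hence
$B\subset A_\X^\perp$, and equality holds because $c_1+c_2=\tau$. The
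relative exterior derivative maps $M^1$ to $M^2$, so $d(B)\subset A_\X$.
\hfill$\Box$

\section{A lower bound on the number of moduli}

\pt{5.1}{}
Let $(Y,S)$ be a pair. One has $\Theta_Y(-S)\cong\Omega^{[2]}_Y$. Reflexive
forms extend to a resolution $\tilde Y$, the singularities being isolated
and rational \cite{vSS}, and $h^1(\OO_{\tilde Y})=h^2(\OO_{\tilde Y})=0$.
By Hodge symmetry and Serre duality,
\begin{equation}\tag{5.1.1}
h^0(\Omega^{[2]}_Y)=0,\qquad h^3(\Omega^{[2]}_Y)=h^0(\Omega^{[1]}_Y)=0 .
\end{equation}
Line bundles on $Y$ extend uniquely to its deformations. Embed $Y$ by a
sufficiently ample complete linear system, and consider the scheme
parametrizing embedded deformations of $Y$ together with an embedding of
$S$. By (5.1.1), the projective group acts on it with finite stabilizers
near the given point. A transverse slice $D$ carries a projective family
which is a universal deformation fixing $S$ at each of its points.

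After shrinking $D$, all fibres are pairs. Indeed, rational Gorenstein
singularities are stable under deformation \cite{El}, and $K+S$ stays
trivial.

\pt{5.2}{Lemma.}
{\it In the situation of (2.6),
\[
2\chi(\Omega^{[2]}_Y)=e(Y^\circ)-2\chi(\OO_Y)
+\sum_x\bigl(\tau(Y,x)+\epsilon(Y,x)\bigr).
\]}

\begin{proof}
The analytic complex $\Omega^{[\bullet]}_Y$ resolves $\C$ on $Y^\circ$. Its
two hypercohomology spectral sequences, together with
$\chi(\omega_Y)=-\chi(\OO_Y)$, give
\[
2\chi(\OO_Y)-\chi(\Omega^{[1]}_Y)+\chi(\Omega^{[2]}_Y)
=e(Y^\circ)+\sum_x\epsilon(Y,x).
\]
Next consider the sheaves $\mathcal{E}xt^i(\Omega^{[2]}_Y,\omega_Y)$. For
$i=0$ this is $\Omega^{[1]}_Y$. For $i=1$ it is supported at the singular
points, with stalk dual to $\HH^2_x(\Omega^{[2]}_Y)=T^1_{(Y,x)}$. For $i>1$
it vanishes, by reflexivity. So Serre duality gives
\[
\chi(\Omega^{[1]}_Y)+\chi(\Omega^{[2]}_Y)=\sum_x\tau(Y,x).
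\]
The lemma is the sum of these two equalities.
\end{proof}

\medskip
For Calabi--Yau threefolds, the next statement is close to
\cite[\S\,2]{Gr}. We give a direct proof which also covers the case
$S\neq\varnothing$. Write $h^i=h^i(Y,\Theta_Y(-S))$.

\pt{5.3}{Lemma.}
{\it Let $\Lambda$ be the completed local ring of $\prod_x\Def(Y,x)$. Then
the completed local ring of $D$ has the form
$\hat\OO_D=\Lambda[[u_1,\dots,u_{h^1}]]/J$, where $J$ is generated by at
most $h^2-\rho(Y)$ elements.}

\begin{proof}
\emph{Step 1: the obstruction.} Let $A'\to A$ be a small extension of Artin
rings with kernel $I$. Suppose given a deformation $Y_A$ fixing $S$, and
liftings to $A'$ of its germs at the singular points. Cover $Y$ by small
Stein open sets, with each singular point in only one of them. Lift $Y_A$ on
each open set, using the given lifting at the singular points. The overlaps
are smooth, so the glueing maps lift to isomorphisms which are the identity
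on $S$. Their failure to satisfy the cocycle condition is a class
\[
o\in\HH^2(\Theta_Y(-S))\otimes I .
\]
If $o=0$, then $Y_A$ has a lifting fixing $S$ with the prescribed germs.

\emph{Step 2: $\rho(Y)$ linear conditions on $o$.} Let $\mathcal L$ be a
line bundle on $Y$. It extends to $Y_A$, and its restriction to
$S\times\mathrm{Spec}(A)$ is constant because $h^1(\OO_S)=0$. Repeat Step~1
for $(Y_A,\mathcal L_A)$, lifting the glueings so that they are the constant
ones along $S$. This lifts $o$ to
$\HH^2(\mathcal E_{\mathcal L}(-S))\otimes I$, where
\[
0\to\OO_Y\to\mathcal E_{\mathcal L}\to\Theta_Y\to0
\]
is the Atiyah extension. Therefore $o$ is killed by the cup product
\[
c_1(\mathcal L):\HH^2(\Omega^{[2]}_Y)\to\HH^3(\OO_Y(-S))=\HH^3(\omega_Y)=\C .
\]
Let $H$ be ample. Up to a non-zero constant, this linear form takes the
value $\mathcal L\cdot\mathcal L'\cdot H$ on the class
$c_1(\mathcal L')c_1(H)$. This pairing is non-degenerate on $N^1(Y)$ by the
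Hodge index theorem. So $o\in O\otimes I$, for a fixed subspace
$O\subset\HH^2(\Theta_Y(-S))$ of dimension $h^2-\rho(Y)$.

\emph{Step 3: the equations.} The kernel of the differential of
$D\to\prod\Def(Y,x)$ is the space $\HH^1(\Theta_Y(-S))$ of locally trivial
deformations. So $\hat\OO_D=Q/J$, with $Q=\Lambda[[u_1,\dots,u_{h^1}]]$ and
$J\subset\m_\Lambda Q+\m_Q^2$. For large $n$, the extension
$Q/(\m_QJ+\m_Q^n)\to Q/(J+\m_Q^n)$ is small, with kernel $J/\m_QJ$. The
$\Lambda$-algebra structure provides liftings of the germs. Steps 1 and 2
then give a linear map
\[
(J/\m_QJ)^\vee\to O,
\]
and it suffices to prove that this map is injective.

Suppose it kills $\lambda\neq0$, and let $A'\to A$ be the quotient extension
defined by $\lambda$, with one-dimensional kernel. By Step~1 and
universality, $\hat\OO_D\to A$ lifts to a map $g:\hat\OO_D\to A'$ inducing
the prescribed liftings of the germs. The local families are semi-universal,
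so $g$ is a map of $\Lambda$-algebras. The two maps $Q\to A'$ given by $g$
and by the projection then differ by a $\Lambda$-derivation with values in
the kernel. Such a derivation kills $\m_\Lambda Q+\m_Q^2$, so the two maps
agree on $J$. But the first one kills $J$ and the second one does not, a
contradiction.
\end{proof}

\pt{5.4}{Proposition.}
{\it Every irreducible component $W$ of $D_Z$ has dimension at least
$\rho(Y)+\chi(\OO_Y)-\frac12e_Z$.}

\begin{proof}
One has
\begin{align*}
\dim W&\geq\textstyle\sum_x\dim Z_x+h^1-h^2+\rho(Y)&&\text{by Lemma (5.3)}\\
&=\textstyle\sum_x\dim Z_x-\chi(\Omega^{[2]}_Y)+\rho(Y)&&\text{by (5.1.1)}\\
&=\rho(Y)+\chi(\OO_Y)-\tfrac12e_Z&&\text{by Theorem (2.3) and Lemma (5.2).}
\end{align*}
In the last line the analytic invariants $\tau$ and $\epsilon$ cancel.
\end{proof}

\section{An upper bound on the number of moduli}

\pt{6.1}{}
Let $(Y,S)$ be a pair. Since the singularities are isolated,
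$\mathrm{IH}^i(Y)=\HH^i(Y^\circ)$ for $i\leq2$, and $\mathrm{IH}^3(Y)$ is
the image of $\HH^3_c(Y^\circ)\to\HH^3(Y^\circ)$. The latter is a pure Hodge
structure of weight $3$.

For $i\leq2$ the restriction $\HH^i(\tilde Y)\to\HH^i(Y^\circ)$ is
surjective. Hence $b_1(Y^\circ)=0$, and $\HH^2(Y^\circ)$ is spanned by
divisors. In particular $\sigma(Y)=0$ if $Y$ is $\Q$-factorial.

\pt{6.2}{Proposition.}
{\it Let $B\subset D$ be a connected locally closed complex submanifold. For
all $b\in B$ outside a set of measure zero, the fibre $Y'$ over $b$
satisfies
\[
\dim B\leq\tfrac12\,ih^3(Y')-1+\chi(\OO_Y).
\]}

The use of a simultaneous resolution over a general point is as in
\cite{NS}.

\begin{proof}
Resolve the total space of the family over $B$ by a modification supported
on the critical locus, in such a way that the preimage of this locus is a
divisor with simple normal crossings. By Sard's theorem, almost every $b$ is
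a regular value on all the strata. Near such a point we have a family of log
resolutions. Call $(\tilde Y',E)$ the member over $b$, with $E$ reduced.

The Kodaira--Spencer map $T_bB\to\HH^1(Y'^\circ,\Theta(-S))$ is injective.
Indeed the family over $D$ is universal at $b$, and a first order
deformation of the normal variety $Y'$ is determined by its restriction to
$Y'^\circ$. This map factors through
$\HH^1(\tilde Y',\Theta(-\log E)(-S))$.

As $Y'$ is canonical, $K_{\tilde Y'}+S$ is linearly equivalent to an
effective exceptional divisor. Therefore
\[
\Theta(-\log E)(-S)\cong\Omega^2(\log E)(-K_{\tilde Y'}-S-E)
\subset\Omega^2(\log E)(-E).
\]
So $\dim B$ is at most the rank of
\[
\HH^1\bigl(\tilde Y',\Omega^2(\log E)(-E)\bigr)\longrightarrow
\HH^1\bigl(\tilde Y',\Omega^2(\log E)\bigr).
\]
This map is $\mathrm{Gr}^2_F$ of $\HH^3_c(Y'^\circ)\to\HH^3(Y'^\circ)$. By
strictness \cite{De}, its rank is the Hodge number $h^{2,1}$ of
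$\mathrm{IH}^3(Y')$. The Hodge number $h^{3,0}$ is
$h^0(\omega_{\tilde Y'})=1-\chi(\OO_Y)$, and
$h^{3,0}+h^{2,1}=\frac12ih^3(Y')$.
\end{proof}

\pt{6.3}{Lemma.}
{\it Let $Y'$ be a fibre over a point of $D_Z$ close to the origin, with
induced Milnor fibres $F_{x'}$. Then:
\begin{enumerate}
\item[(i)] $e_Z=2+2b_2(Y'^\circ)-ih^3(Y')-2\sum_{x'}\nu(F_{x'})$;
\item[(ii)] $b_2(Y'^\circ)\leq b_2(Y^\circ)$.
\end{enumerate}}

\begin{proof}
Let $Y_0$ be the complement in $Y$ of Milnor balls around the singular
points. Then $Y'$ is obtained from $Y_0$ by glueing, along each link $L_x$,
the fibre $X'_x$ over $z_x$ of the local deformation.

(i) The manifold $F_x$ is obtained from $X'_x$ by replacing a conical
neighbourhood of each singular point $x'$ by $F_{x'}$. Links have Euler
characteristic zero, so
\[
e_Z=e(Y'^\circ)+\sum_{x'}\bigl(1+b_2(F_{x'})-b_3(F_{x'})\bigr).
\]
The Euler characteristic of $\mathrm{IH}^\bullet(Y')$ can be computed by
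Poincar\'e duality, and also from the stalks of the intersection complex.
This gives
\[
2+2b_2(Y'^\circ)-ih^3(Y')=e(Y'^\circ)+\sum_{x'}\bigl(1+b_2(L_{x'})\bigr).
\]
Subtracting one equality from the other gives (i).

(ii) By excision and Lefschetz duality,
\[
\HH^2(Y'^\circ,Y_0)\cong\bigoplus_x\HH_4(X'_x,\mathrm{Sing}\,X'_x)
=\bigoplus_x\HH_4(X'_x).
\]
This vanishes because the interior of $X'_x$ is Stein. So $\HH^2(Y'^\circ)$
embeds in $\HH^2(Y_0)=\HH^2(Y^\circ)$.
\end{proof}

\section{Vanishing cycles}

In this Section we give two criteria for the condition in Definition~(2.8).

\pt{7.1}{Lemma.}
{\it Let $X$ be a smoothable canonical singularity with $\Def(X)$ smooth.
Then $b_3(F)\geq\tau\geq1$.}

\begin{proof}
On an isolated rational singularity the reflexive de Rham complex is exact
in degrees $1$ and $2$ \cite{CF}, so $\epsilon(X)\leq1$. Corollary~(2.4)
gives $b_3(F)=\tau+1-\epsilon(X)+b_2(F)\geq\tau$. Finally $\tau\geq1$,
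because $X$ is singular and smoothable.
\end{proof}

\pt{7.2}{Proposition.}
{\it Let $Z$ be a smoothing component of a canonical singularity $X$, and
$\tilde Z$ its normalization. Then $Z$ has vanishing cycles in each of the
following cases:
\begin{enumerate}
\item[(i)] $\Def(X)$ is smooth;
\item[(ii)] among the points of $\tilde Z$ with singular fibre, those whose
fibre has a singular point with smooth deformation space (e.g., a node) are
dense.
\end{enumerate}}

\begin{proof}
The singular points of nearby fibres are canonical \cite{El}. In case (i)
they have smooth deformation spaces by openness of versality, and
Lemma~(7.1) applies.

In case (ii), let $z\in\tilde Z$ have singular fibre, and choose Milnor
balls around its singular points. The space $\tilde Z$ is locally
irreducible, so the locus of smooth fibres is connected near $z$. Thus the
Milnor fibres $F_{x'}$ do not depend on the arc through $z$.

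Choose $z''$ close to $z$ whose fibre has a singular point $x''$ with smooth
deformation space. This point lies in the ball around some $x'$. Let $X''$
be the part of the fibre over $z''$ inside this ball. The Milnor fibres of
the singular points of $X''$ form a subspace $G\subset F_{x'}$, and
\[
\HH_4(F_{x'},G)=\HH_4(X'')=0 .
\]
So $\HH_3(G)$ embeds in $\HH_3(F_{x'})$. It is non-zero by Lemma~(7.1)
applied to $x''$.
\end{proof}

\end{document}
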